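\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Play}{\textsc{Play}}
\newcommand{\Repair}{\textsc{Repair}}

\title{Tight Bounds for Dynamic Low-Stretch Trees in Weighted Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to constant factors in the exponents, the trade-off between average stretch and update time for maintaining a spanning tree of a weighted graph under edge insertions and deletions. For every $k$ up to order $\sqrt{\log n/\log\log n}$, update time $n^{\Theta(1/k)}$ corresponds to average stretch $(\log n)^{\Theta(k)}$. In particular, polylogarithmic stretch requires polynomial update time, and the smallest simultaneous bound on stretch and update time is $2^{\Theta(\sqrt{\log n\log\log n})}$. This is the stretch of the original construction of Alon, Karp, Peleg, and West, which has long been surpassed in the static setting.

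The lower bound is unconditional. It counts only the changes made to the tree, applies to randomized algorithms facing an oblivious adversary, and uses two distinct edge weights. Its proof nests many parallel copies of a hypercube gadget, so that few updates make a large part of the tree obsolete. The matching algorithm repairs earlier trees with the help of linear graph sketches and has amortized update time $\tilde O(m^{1/k})$.
\end{abstract}

\section{Introduction}

The \emph{stretch} of an edge in a spanning tree is the length of the tree path between its endpoints, divided by the weight of the edge. Alon, Karp, Peleg, and West~\cite{AKPW95} showed that every weighted graph on $n$ nodes has a spanning tree of average stretch $2^{O(\sqrt{\log n\log\log n})}$. Such \emph{low-stretch trees} became a basic tool of fast graph algorithms, first as preconditioners for Laplacian systems~\cite{ST14} and later inside the data structures for minimum-cost flow in almost-linear time~\cite{CKLPPS22}. Both applications need the trees for weighted graphs.

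Forster and Goranci~\cite{FG19} gave the first algorithm that maintains a low-stretch tree while edges are inserted and deleted. For unweighted graphs they obtained average stretch $n^{o(1)}$ with update time $n^{1/2+o(1)}$. Their algorithm, like its successors, builds the tree in levels, and the losses of the levels multiply. The construction of Alon et al.\ has the same weakness, but in the static setting it can be avoided: polylogarithmic stretch is achievable in nearly linear time~\cite{EEST08,AN19}. This raises the question whether it can be avoided in the dynamic setting too. Can one have polylogarithmic stretch together with polylogarithmic update time?

We show that for weighted graphs the answer is no, even if $n^{o(1)}$ update time is allowed. An adversary can force any algorithm to work in levels and to lose a polylogarithmic factor on each of them. We also give an algorithm that loses no more than this.

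\paragraph*{Related Work.}
In the static setting, Alon et al.\ proved a lower bound of $\Omega(\log n)$ on the average stretch. Elkin et al.~\cite{EEST08} obtained the first polylogarithmic upper bound, Abraham and Neiman~\cite{AN19} achieved $O(\log n\log\log n)$, and a recent preprint of Hajiaghayi~\cite{Haj26} gives $O(\log n)$.

The dynamic problem was posed by Baswana et al.~\cite{BKS12}. After~\cite{FG19}, Chechik and Zhang~\cite{CZ20} achieved $n^{o(1)}$ for both stretch and update time in unweighted graphs. Van den Brand et al.~\cite{BCK23} achieved this deterministically for polynomially bounded weights. For trees that need not be subgraphs, Forster, Goranci, and Henzinger~\cite{FGH21} obtained expected stretch $(\log n)^{O(k)}$ with update time $m^{1/k+o(1)}(\log n)^{O(k)}$. Related hierarchies, based on the $j$-trees of Madry~\cite{Mad10}, have been maintained for cut problems~\cite{CGHPS20,GHKMZ26}.

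We are not aware of an earlier lower bound for dynamic low-stretch trees beyond the static one. The conditional lower bounds for dynamic distance oracles~\cite{ABKZ22} concern the time needed to approximate the distance of a given pair of nodes, about which a bound on the average stretch says little.

\paragraph*{Our Results.}
The \emph{recourse} of an algorithm is the number of edges that enter or leave its forest. It is a lower bound on the running time of any algorithm that reports these changes. Our main result is the following.

\begin{theorem}\label{thm:lower}
Let $n$ be sufficiently large and let $1\le k\le\frac15\sqrt{\log n/\log\log n}$ be an integer. Consider any randomized fully dynamic algorithm that maintains a spanning forest of a weighted $n$-node graph with expected amortized recourse at most $n^{1/(18k)}$. Then there is a fixed sequence of updates after which the forest has average stretch at least $(\log n)^{k/9}$ with probability at least $3/4$. The sequence uses only the weights $1$ and $W$, for an integer $W\le n^2$.
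\end{theorem}

The theorem places no restriction on the running time or the space of the algorithm. Taking $k=\lceil 9C\rceil+1$, and taking $k$ as large as allowed, gives the two ends of the trade-off.

\begin{corollary}\label{cor:ends}
In weighted graphs, expected average stretch $O(\log^C n)$ for a constant $C\ge1$ requires amortized recourse $n^{\Omega(1/C)}$. For every algorithm, the expected average stretch or the amortized recourse is $2^{\Omega(\sqrt{\log n\log\log n})}$.
\end{corollary}

Our second result shows that these bounds are attained, and not only for recourse.

\begin{theorem}\label{thm:upper}
Let $1\le k\le\log n$ be an integer. For graphs with at most $m$ edges and polynomially bounded integer weights, there is a fully dynamic algorithm with amortized update time $\tilde O(m^{1/k})$ that maintains a forest $T$ in the graph with the following guarantee against an oblivious adversary. At any given time, $T$ is a spanning forest with high probability, and conditioned on this its expected average stretch is $(\log n)^{O(k)}$.
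\end{theorem}

Here the polylogarithmic factor in the update time does not depend on $k$. Thus, throughout the range of Theorem~\ref{thm:lower}, update time $n^{\Theta(1/k)}$ corresponds to stretch $(\log n)^{\Theta(k)}$. For $k=\Theta(\sqrt{\log n/\log\log n})$ both quantities are $2^{\Theta(\sqrt{\log n\log\log n})}$.

The weights can be removed from the lower bound if the algorithm has to bound the expected stretch of each single edge, as in a probabilistic embedding into spanning trees.

\begin{corollary}\label{cor:unweighted}
Let $n$ be sufficiently large and let $1\le k\le\frac1{12}\sqrt{\log n/\log\log n}$ be an integer. For any algorithm that maintains a spanning forest of an unweighted $n$-node graph with expected amortized recourse at most $n^{1/(90k)}$, there is a sequence of updates after which some edge has expected stretch at least $(\log n)^{k/10}$.
\end{corollary}

Two settings are not covered by our lower bound. One is the \emph{average} stretch in \emph{unweighted} graphs, which is the setting of~\cite{FG19,CZ20}. The other is that of trees that are not subgraphs of the input graph.

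\paragraph*{Structure of this Paper.}
Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:overview} explains the ideas. The lower bound is proved in Section~\ref{sec:lower}, and the algorithm is presented in Section~\ref{sec:upper}. These two sections can be read independently.

\section{Preliminaries}\label{sec:prelim}

\paragraph*{Graphs.}
Graphs are undirected and have positive edge weights $w$, which act as lengths. Logarithms are to base $2$, and $\tilde O(\cdot)$ hides factors polylogarithmic in $n$. Let $T$ be a forest in $G$. For an edge $e=(u,v)$ of $G$ we write $\dist_T(e)$ for $\dist_T(u,v)$, which is infinite if $T$ does not connect $u$ and $v$. The \emph{stretch} of $e$ is $\dist_T(e)/w(e)$. The \emph{total} and the \emph{average stretch} are the sum and the mean of this quantity over all edges of $G$. For a subgraph $X$ of $G$, we let $T[X]$ be the forest on the nodes of $X$ formed by the edges that belong to both $T$ and $X$.

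\paragraph*{Dynamic Algorithms.}
A fully dynamic algorithm starts from the empty graph on $n$ nodes. It receives edge insertions and deletions one at a time, and after each of them it holds a forest in the current graph. The adversary is \emph{oblivious}: the updates do not depend on the random choices of the algorithm. The algorithm has \emph{expected amortized recourse} $R$ if, on every sequence of $q$ updates, its expected total recourse is at most $Rq+P$, where $P$ is an arbitrary quantity that depends only on $n$. The lower bound also applies to algorithms whose forest sometimes fails to be spanning, since such a forest has infinite stretch.

\section{Technical Overview}\label{sec:overview}

\paragraph*{Lower Bound.}
Consider a graph with $V$ edges of equal weight in which two nodes, the \emph{poles}, are $\ell$ hops apart. The poles can be separated by cutting at most $V/\ell$ edges. Now put two such graphs in parallel. A spanning tree connects the poles through only one of them, so it induces a cut in the other, and every edge of this cut has stretch at least $\ell$. If the tree induces a cut of size $V/\ell$, this is harmless. We will force it to induce a cut that is larger by a factor of $(\log n)^{\Omega(k)}$.

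We use edges of very small weight as \emph{plugs}. A low-stretch tree must contain all of them, so by moving a plug the adversary can identify two nodes at the cost of two updates. Take a gadget with a set of terminals, and let a huge number of copies of it share these terminals. Inside each copy, the tree attaches every node to some terminal. The adversary now plugs the terminals at random into a row of nodes that runs from one pole to the other. This takes few updates, while revising the attachments takes at least one change \emph{per copy}. So nearly all copies keep attachments that were chosen before the plugs were known.

We need a gadget for which all attachments chosen in advance are bad. We use a $d$-dimensional hypercube in which every node is tied to its own terminal by paths of length $d^{1/4}$. Hypercubes with pendant terminals are known from lower bounds for cut sparsifiers~\cite{CLLM10,MM10}, which build on the integrality gap for $0$-extension~\cite{CKR05}. The additional property that we need is that the gap is witnessed by random $1$-Lipschitz maps into a \emph{line}. This lets us arrange the gadgets between two poles while losing only a constant factor. The result is a two-pole graph whose induced cut is too large by a factor of $\Omega(d^{1/4})$.

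We then use this graph in place of each edge of the gadget, and repeat $k$ times. The factors multiply, and the size is $2^{O(dk)}$, so we can take $d=\Theta(\log n/k)$. Higher levels have fewer plugs and are rewired more often, which makes the argument work for amortized recourse. This use of several time scales is in the spirit of the chronogram method~\cite{FS89}.

\paragraph*{Algorithm.}
Suppose we have a good tree for a graph that has since received $x$ updates. We break the tree into $O(x)$ pieces, contract them, and reconnect them by a static low-stretch tree. This step follows the $j$-trees of Madry~\cite{Mad10} and the rooted forests of Chen et al.~\cite{CKLPPS22}. It changes $O(x)$ edges and loses a polylogarithmic factor. With $k$ snapshots of geometrically decreasing age, the current tree is the outcome of only $k$ such repairs.

The contracted graph may have far more than $x$ edges. We never maintain it. As in the connectivity algorithm of Kapron, King, and Mountjoy~\cite{KKM13}, we store linear sketches of the input graph on the trees. From these we extract a cut sparsifier of the contracted graph in time $\tilde O(x)$. A cut sparsifier suffices because the total stretch can be expressed through the cuts of the tree, as in~\cite{KLP16,FG19}. No level passes updates to the next, so the number of updates does not grow from level to level.

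\section{Lower Bound}\label{sec:lower}

Throughout this section, $D\ge1000$ and $k\ge1$ are integers such that $d:=D^4$ satisfies $d^k\le2^d$. In particular $k\le d$. We set
\[
\Lambda=2d,\quad \eta=\tfrac32\,d\,2^d,\quad B=2^d,\quad M=2^{5d},\quad N=BM\eta,\quad W=N^{2k},\quad \mu=\frac{D}{120\Lambda}.
\]
Note that $N\le2^{8d}$ and $4/\mu=960D^3\le d$.

\subsection{The Gadget}

The gadget $H$ contains the hypercube on $\{0,1\}^d$. For every cube node $x$ it also contains a \emph{terminal} $\hat x$, which is joined to $x$ by $D^3$ internally disjoint paths with $D$ edges each. We call these paths the \emph{ties} of $x$. The gadget has $d2^{d-1}+D^42^d=\eta$ edges.

A \emph{labeling} is a map $\pi$ from the nodes of $H$ to its terminals that fixes every terminal.

We define a random \emph{height} function $h$ on the nodes of $H$. Choose $\sigma\in\{-1,1\}^d$ and, for every cube node $x$, a sign $\xi_x\in\{-1,1\}$, all independently and uniformly. Let $h(x)=\langle\sigma,x\rangle$. The node that is $i$ steps from $x$ on one of its ties gets height $h(x)+i\xi_x$, so $h(\hat x)=h(x)+D\xi_x$. The heights of adjacent nodes differ by $1$, and all heights lie in $[-\Lambda,\Lambda]$.

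Thus the heights vary by a total of $\eta$ along the edges. If every node takes the height of its label, they vary by much more.

\begin{lemma}\label{lem:gadget}
For every labeling $\pi$,
\[
\E\Bigl[\sum_{(u,v)\in E(H)}\bigl|h(\pi(u))-h(\pi(v))\bigr|\Bigr]\ \ge\ \frac{D\eta}{30}.
\]
\end{lemma}

\begin{proof}
Let $x\ne y$ be cube nodes at Hamming distance $r$. Then $h(\hat x)-h(\hat y)=S+D(\xi_x-\xi_y)$, where $S$ is a sum of $r$ independent signs. The two summands are independent and have mean zero. By Jensen's inequality, the expected absolute value of their sum is at least that of either summand. We have $\E|D(\xi_x-\xi_y)|=D$. Moreover $\E[S^2]=r$ and $\E[S^4]\le3r^2$, so H\"older's inequality gives $\E|S|\ge\sqrt{r/3}$. Hence
\begin{equation}\label{eq:pair}
\E\,|h(\hat x)-h(\hat y)|\ \ge\ \max\bigl\{D,\sqrt{r/3}\bigr\}.
\end{equation}
Partition the cube nodes into classes according to their labels. Call a class \emph{small} if it has at most $2^{3d/4}$ nodes, and \emph{large} otherwise.

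Suppose first that at least $2^{d-1}$ cube nodes lie in small classes. By the edge-isoperimetric inequality for the hypercube~\cite{Har64}, every nonempty set $U$ of cube nodes is left by at least $|U|(d-\log|U|)$ cube edges. For a small class this is at least $|U|d/4$. Each edge is counted at most twice, so at least $d2^d/16$ cube edges have differently labeled endpoints. By~\eqref{eq:pair} they contribute at least $Dd2^d/16=D\eta/24$.

Otherwise at least $2^{d-1}$ cube nodes lie in large classes. By the entropy bound on binomial sums, a Hamming ball of radius $d/8$ has at most $2^{0.55d}\le\frac12\,2^{3d/4}$ nodes. So if a large class has label $\hat y$, at least half of its nodes are at distance more than $d/8$ from $y$. In total there are at least $2^{d-2}$ such nodes $x$. Each tie of $x$ starts with label $\hat y$ and ends with label $\hat x$. By the triangle inequality and~\eqref{eq:pair}, it contributes at least $\sqrt{d/24}\ge D^2/5$. The ties are edge-disjoint, so together they contribute at least $2^{d-2}\cdot D^3\cdot D^2/5=D\eta/30$.
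\end{proof}

A \emph{random wiring} consists of a random height function $h$ and an independent uniform shift $\tau\in\{-\Lambda,\dots,2\Lambda\}$. For an integer $z$ let $[z]=\min\{\Lambda,\max\{0,z\}\}$. The wiring assigns to every node $v$ of $H$ the \emph{position} $p(v)=[\tau+h(v)]$. The positions of adjacent nodes differ by at most $1$.

A \emph{side} is a set $A\subseteq\{0,\dots,\Lambda\}$ with $0\in A$ and $\Lambda\notin A$. Given a labeling $\pi$ and a wiring, we say that $A$ \emph{separates} the edge $(u,v)$ of $H$ if exactly one of $p(\pi(u))$ and $p(\pi(v))$ lies in $A$.

\begin{lemma}\label{lem:separate}
Fix a labeling $\pi$ and a side $A$. Under a random wiring, the expected fraction of the edges of $H$ that $A$ separates is at least $\mu$.
\end{lemma}

\begin{proof}
Fix $h$ and an edge whose two labels have heights $a<b$. We have $[z]\in A$ for all $z\le0$ and $[z]\notin A$ for all $z\ge\Lambda$. Therefore every residue class modulo $b-a$ contains an integer $z$ with $[z]\in A$ and $[z+b-a]\notin A$. The shift $\tau=z-a$ then separates the edge. This shift is in the allowed range, because $\tau+a<\Lambda$ and $\tau+b>0$. So at least $b-a$ of the $3\Lambda+1\le4\Lambda$ shifts separate the edge. Summing over the edges and applying Lemma~\ref{lem:gadget}, the expected number of separated edges is at least $D\eta/(120\Lambda)=\mu\eta$.
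\end{proof}

\subsection{The Graph}

The graph has \emph{heavy} edges of weight $W$ and \emph{plugs} of weight $1$. It is assembled from \emph{blocks}, each of which has two distinguished nodes, its \emph{poles}. A block of level $0$ is a heavy edge, and its poles are its endpoints. For $j\ge1$, a block of level $j$ consists of the following parts.
\begin{enumerate}
\item There are $\Lambda+1$ \emph{sockets} $y_0,\dots,y_\Lambda$. The poles are $y_0$ and $y_\Lambda$. Consecutive sockets are joined by a \emph{spine path} of $\Lambda^{j-1}$ heavy edges.
\item There are $B$ \emph{bundles}. A bundle consists of $M$ \emph{copies} of $H$ that share their $2^d$ terminals and are otherwise disjoint. In every copy, each edge $(u,v)$ of $H$ is replaced by a new block of level $j-1$ with poles $u$ and $v$.
\item Every bundle has a wiring. Each terminal $t$ of the bundle is joined to the socket $y_{p(t)}$ by a plug, which we call a plug of level $j$.
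\end{enumerate}
We call the $N$ blocks from the second item the \emph{sub-blocks}. A copy, which we also say has level $j$, is regarded as the union of its sub-blocks. It contains plugs of lower levels, but none of level $j$.

The graph $G$ consists of two blocks of level $k$ that have the same poles and are otherwise disjoint. Only the wirings will change over time. Every block is connected and meets the rest of $G$ only in its poles. Every copy meets the rest of $G$ only in its terminals.

For $1\le j\le k$, the number of plugs of level $j$ is
\[
u_j=2N^{k-j}\cdot B2^d ,
\]
and the number of copies of level $j$ is $u_jM/2^d$. A block of level $k$ has $N^k\sum_{i=0}^k(\Lambda/N)^i\le1.1N^k$ heavy edges, and $\sum_ju_j\le2u_1\le N^k/2$. So $G$ has $m\le3N^k$ edges. Since $G$ is connected, it has at most $4N^k\le2^{9dk}$ nodes.

\begin{observation}\label{obs:plugs}
The plugs form a forest.
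\end{observation}

\begin{proof}
Direct each plug from its terminal to its socket. A node is a terminal of at most one bundle, so it has at most one outgoing plug, and every cycle of plugs would be a directed cycle. But if a socket of a block of level $j$ is a terminal, then it is a terminal at level $j+1$. So the levels increase along every directed path.
\end{proof}

\begin{lemma}\label{lem:distance}
Every path between the poles of a block of level $j$, inside this block, contains at least $\Lambda^j$ heavy edges.
\end{lemma}

\begin{proof}
This is clear for $j=0$. For $j\ge1$, give the socket $y_i$ position $i$, and give the nodes of each copy of $H$ their positions under the wiring of their bundle. A simple path from $y_0$ to $y_\Lambda$ decomposes into plugs of level $j$, spine paths, and paths between the two poles of a sub-block. A plug does not change the position. Each of the other parts changes it by at most $1$ and, by induction, contains at least $\Lambda^{j-1}$ heavy edges. The position has to change by $\Lambda$.
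\end{proof}

\subsection{The Update Sequence}

To \emph{rewire} level $j$, we draw a new independent random wiring for every bundle of level $j$, and we replace each plug of level $j$ by a deletion and an insertion. This takes $2u_j$ updates. The procedure $\Play(j)$ does the following.
\begin{enumerate}
\item It rewires level $j$.
\item If $j<k$, it calls $\Play(j+1)$ exactly $N$ times.
\end{enumerate}
As $u_j=Nu_{j+1}$, a call of $\Play(j)$ performs $2(k-j+1)u_j$ updates.

The adversary first inserts the $m$ edges of $G$, with arbitrary wirings. It then calls $\Play(1)$ exactly $J$ times. Consider an algorithm with expected amortized recourse at most $2^d$ and additive term $P$. We choose $J$ so large that
\begin{equation}\label{eq:budget}
2^d(m+2kJu_1)+P\ \le\ 4k2^dJu_1 .
\end{equation}
The random sequence does not depend on the random choices of the algorithm, so the right-hand side bounds the expected total recourse.

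The \emph{checkpoint} is the end of a call of $\Play(k)$, chosen uniformly and independently of everything else. For each $j$, let $I_j$ be the call of $\Play(j)$ that contains the checkpoint. It is uniformly distributed among the $JN^{j-1}$ calls of $\Play(j)$. Let $T$ be the forest of the algorithm at the checkpoint, and let $T_j$ be its forest immediately before $I_j$ begins. Two facts follow from the schedule.
\begin{itemize}
\item The wirings of level $j$ in force at the checkpoint are those drawn at the start of $I_j$. They are independent of $T_j$.
\item The edges of a copy of level $j$ do not change during $I_j$.
\end{itemize}
We call a copy $K$ of level $j$ \emph{touched} if $T[K]\ne T_j[K]$.

\begin{lemma}\label{lem:touched}
For each $1\le j\le k$, the expected fraction of the copies of level $j$ that are touched is at most $4k2^{-3d}$.
\end{lemma}

\begin{proof}
The calls of $\Play(j)$ are disjoint in time, and $u_1=N^{j-1}u_j$. By~\eqref{eq:budget}, the expected recourse during $I_j$ is therefore at most $4k2^du_j$. The copies of level $j$ are edge-disjoint, so the number of touched copies is at most this recourse. Dividing by the number $u_jM/2^d$ of copies gives $4k2^{2d}/M=4k2^{-3d}$.
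\end{proof}

\subsection{Analysis of the Stretch}

From now on, $G$ is the graph at the checkpoint. We call $T$ \emph{regular} if it is a spanning tree of $G$ that contains all plugs.

Suppose that $T$ is regular, and let $X$ be a block. Every node of $X$ is connected in $T[X]$ to a pole of $X$. So either $T[X]$ is connected, or it has exactly two components, one for each pole. In the second case we call $X$ \emph{split}. The \emph{width} of a split block is the number of its heavy edges that join the two components. Let
\[
\omega_j=(N\mu/4)^j .
\]
A block of level $j$ is \emph{thin} if it is split and its width is less than $\omega_j$. No block of level $0$ is thin. If $T$ is not regular, we call no block thin. Our goal is to show that thin blocks are rare on every level.

For a copy $K$ of level $j$, we read off a labeling $\pi_K$ from the \emph{earlier} forest $T_j$. Terminals are labeled by themselves. Any other node of $H$ is labeled by the first terminal, in a fixed order, to which it is connected in $T_j[K]$. If there is none, it gets the first terminal overall.

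The copies in a block $Y$ of level $j$ have a total of $N$ edges of $H$, one for each sub-block. We call $Y$ \emph{balanced} if every side separates at least $N\mu/2$ of them, with respect to the labelings $\pi_K$ and the wirings at the checkpoint.

\begin{lemma}\label{lem:balanced}
Each block of level $j\ge1$ is balanced with probability at least $1-2^{-3d}$.
\end{lemma}

\begin{proof}
Condition on the choice of the checkpoint and on everything that happens before $I_j$. This fixes all labelings $\pi_K$ of level $j$, while the $B$ wirings of the block remain independent and random. Fix a side $A$. For each bundle, consider the fraction of its $M\eta$ edges of $H$ that $A$ separates. These $B$ random variables are independent, lie in $[0,1]$, and have mean at least $\mu$ by Lemma~\ref{lem:separate}. By the Chernoff bound, their sum is less than $B\mu/2$ with probability at most $e^{-B\mu/8}$. A union bound over the sides gives a failure probability of at most $2^{2d}\exp(-2^d/(1920D^3))\le2^{-3d}$.
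\end{proof}

\begin{lemma}\label{lem:width}
Suppose that $T$ is regular. Let $Y$ be a split and balanced block of level $j\ge1$ that has $a$ touched copies and $b$ thin sub-blocks. Then the width of $Y$ is at least $(N\mu/2-\eta a-b)\,\omega_{j-1}$.
\end{lemma}

\begin{proof}
Let $A$ be the set of all $i$ such that $y_i$ is connected to $y_0$ in $T[Y]$. As $Y$ is split, $A$ is a side. Since $T$ contains all plugs, a terminal $t$ of one of the bundles of $Y$ lies in the component of $y_0$ if and only if $p(t)\in A$.

Let $K$ be an untouched copy in $Y$. As $T$ is spanning, every node $u$ of $H$ is connected to some terminal in $T[K]=T_j[K]$. Hence $u$ is connected to $\pi_K(u)$ in $T[K]$. It follows that if $A$ separates an edge $(u,v)$ of this copy, then $u$ and $v$ lie in different components of $T[Y]$. The sub-block $X$ with poles $u$ and $v$ is then split, and the two components of $T[X]$ lie in different components of $T[Y]$. So every edge counted in the width of $X$ is also counted in the width of $Y$.

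Since $Y$ is balanced, $A$ separates at least $N\mu/2$ edges. At most $\eta a$ of them belong to touched copies, and at most $b$ correspond to thin sub-blocks. Each of the others contributes at least $\omega_{j-1}$, and distinct sub-blocks are edge-disjoint.
\end{proof}

\begin{lemma}\label{lem:thin}
With probability at least $1-2^{-d}/4$, neither block of level $k$ is thin.
\end{lemma}

\begin{proof}
Let $\beta_j$ be the expected fraction of the blocks of level $j$ that are thin, so $\beta_0=0$. By Lemma~\ref{lem:width}, a thin block $Y$ of level $j\ge1$ is unbalanced or satisfies $\eta a+b>N\mu/4$. Using $N=\eta BM$ and $4/\mu\le d$, we obtain
\[
\mathbf 1[Y\text{ is thin}]\ \le\ \mathbf 1[Y\text{ is not balanced}]+d\Bigl(\frac{a}{BM}+\frac bN\Bigr).
\]
Here $a/(BM)$ is the fraction of the copies of $Y$ that are touched, and $b/N$ is the fraction of its sub-blocks that are thin. We average over $Y$ and take expectations. Lemmas~\ref{lem:touched} and~\ref{lem:balanced} give
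\[
\beta_j\ \le\ 2^{-3d}+d\bigl(4k2^{-3d}+\beta_{j-1}\bigr)\ \le\ d\bigl(5k2^{-3d}+\beta_{j-1}\bigr).
\]
Thus $\beta_k\le k\,d^k\cdot5k2^{-3d}\le5k^22^{-2d}$. The probability that one of the two blocks of level $k$ is thin is at most $2\beta_k\le10d^22^{-2d}\le2^{-d}/4$.
\end{proof}

\begin{lemma}\label{lem:stretch}
If neither block of level $k$ is thin, then $T$ has average stretch at least $(D/1440)^k$.
\end{lemma}

\begin{proof}
If $T$ is not spanning, its stretch is infinite. Suppose that $T$ is spanning but misses a plug. By Observation~\ref{obs:plugs}, the tree path between the endpoints of this plug contains a heavy edge. The average stretch is then at least $W/m\ge N^k/3$, which is more than claimed.

Now let $T$ be regular. It cannot connect the two poles inside both blocks of level $k$, so one of these blocks is split. This block has width at least $\omega_k$. For each edge counted in the width, the tree path between its endpoints passes from one pole to the other through the second block. By Lemma~\ref{lem:distance}, such an edge has stretch at least $\Lambda^k$. The total stretch is therefore at least
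\[
\omega_k\Lambda^k=(N\mu\Lambda/4)^k=N^k(D/480)^k .
\]
Dividing by $m\le3N^k$ gives the claim.
\end{proof}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $D=\lfloor(\log n/(9k))^{1/4}\rfloor$ and $d=D^4$. The bound on $k$ gives $\log n/k\ge5\sqrt{\log n\log\log n}$. So for large $n$ we have $D\ge1000$ and
\[
\sqrt{\log n}\ \le\ \frac{\log n}{18k}\ \le\ d\ \le\ \frac{\log n}{9k}.
\]
Moreover $k\log d\le k\log\log n\le\log n/(25k)\le d$, so $d^k\le2^d$ as required. The graph has at most $2^{9dk}\le n$ nodes, and we leave the remaining nodes isolated. We also have $W=N^{2k}\le n^2$.

The recourse of the algorithm is at most $n^{1/(18k)}\le2^d$. By Lemmas~\ref{lem:thin} and~\ref{lem:stretch}, with probability at least $3/4$ the average stretch at the checkpoint is at least $(D/1440)^k$. Since $D\ge(\log n)^{1/8}$, this is at least $(\log n)^{k/9}$ for large $n$. By averaging, the same probability bound holds for some fixed choice of the wirings and the checkpoint.
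\end{proof}

\begin{remark}
Keeping several forests does not help. Suppose that an algorithm maintains up to $n^{1/(18k)}\le2^d$ forests, each with amortized recourse at most $n^{1/(18k)}$. By Lemma~\ref{lem:thin} and a union bound, with probability at least $3/4$ all of them have average stretch at least $(\log n)^{k/9}$ at the checkpoint.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:unweighted}]
Let $n'=\lfloor n^{1/4}\rfloor\ge n^{1/5}$. Then $k$ is in the range of Theorem~\ref{thm:lower} for $n'$, and $n^{1/(90k)}\le(n')^{1/(18k)}$. Take the update sequences above for $n'$ nodes, and replace each heavy edge by a path of $W$ unweighted edges. There are at most $n'$ heavy edges and $W\le(n')^2$, so $n$ nodes suffice.

Run the given algorithm on these sequences. Its forest induces a forest of the weighted graph, which contains a heavy edge exactly when the entire corresponding path is present. The induced forest has the same distances between the original nodes, and its recourse is no larger. Heavy edges are only inserted at the start, so the additional updates affect only the additive term $P$.

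Hence the proof of Theorem~\ref{thm:lower} applies to the induced forest. At some time, some edge of the weighted graph has expected stretch at least $\frac34(\log n')^{k/9}\ge(\log n)^{k/10}$. If this edge is a plug, we are done. Otherwise, by the triangle inequality, one of the $W$ edges that replace it has at least this expected stretch.
\end{proof}

\section{Dynamic Low-Stretch Forest Algorithm}\label{sec:upper}

In this section the weights are integers in $[1,W]$, where $W$ is polynomial in $n$. ``With high probability'' means with probability $1-n^{-a}$ for a constant $a$ of our choice. We give each edge the integer \emph{capacity} $c(e)=\lceil W/w(e)\rceil$ and define
\[
\cost_G(T)=\sum_{e\in E(G)}c(e)\dist_T(e),\qquad \vol(G)=\sum_{e\in E(G)}c(e)w(e).
\]
Since $W\le c(e)w(e)\le2W$, the total stretch of $T$ is at most $\cost_G(T)/W$, and $\vol(G)\le2W|E(G)|$.

\subsection{Tools}

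We use three known results.

\begin{theorem}[\cite{AN19}]\label{thm:static}
Consider a multigraph with $m'\le n^{O(1)}$ edges, positive lengths $\lambda$, and positive capacities $c$. In time $\tilde O(m')$ one can compute a spanning forest $T$ with $\sum_ec(e)\dist_T(e)\le\alpha\sum_ec(e)\lambda(e)$, where $\alpha=O(\log^2n)$ and distances are taken with respect to $\lambda$.
\end{theorem}

Abraham and Neiman state their bound for the average stretch of a graph. The form above follows by replacing each edge $e$ by $\lceil m'c(e)\lambda(e)/\sum_fc(f)\lambda(f)\rceil$ parallel paths, each with two edges of length $\lambda(e)/2$.

\begin{theorem}[\cite{FHHP19}]\label{thm:sampling}
There is a value $\rho=\Theta(\log^2n)$ with the following property. Take an unweighted multigraph with at most $n$ nodes, and let $\gamma_e$ be the size of a minimum cut between the endpoints of $e$. Keep each edge independently with probability $p_e=\min\{1,\rho/\gamma_e\}$ and give it capacity $1/p_e$. Then, with high probability, every cut retains at least half of its capacity.
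\end{theorem}

A \emph{$K$-certificate} of a multigraph is a union of $K$ forests, each of which is a spanning forest of the multigraph without the edges of the previous ones. It contains every edge that lies in a cut with at most $K$ edges.

\begin{theorem}[\cite{AGM12}]\label{thm:sketch}
Let $K=\tilde O(1)$, and consider a multigraph with polynomially many edges. There is a randomized linear sketch of size $\tilde O(1)$ per node with the following properties. Inserting or deleting an edge changes only the sketches of its endpoints and takes time $\tilde O(1)$. Let $x$ disjoint node sets be given, independently of the randomness of the sketch, such that no edge leaves their union. From the sums of the sketches over these sets, one can compute in time $\tilde O(x)$ a $K$-certificate of the multigraph obtained by contracting the sets. The computation is correct with high probability and identifies the original edges.
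\end{theorem}

Let $K=\lceil12\rho\rceil$ and $r_{\max}=\lceil\log(n^2W)\rceil$. View each edge $e$ as $c(e)$ parallel \emph{units}. For $0\le r\le r_{\max}$, let $G^{(r)}$ contain each unit of the current graph independently with probability $2^{-r}$. These choices are made when the edge is inserted. We store at most $K+1$ sampled units of each edge in each $G^{(r)}$. This does not affect cuts with at most $K$ units, and it allows us to sample in time $\tilde O(1)$. A \emph{sketch family} consists of the samples $G^{(r)}$ and a sketch from Theorem~\ref{thm:sketch} for each of them.

We store forests in Euler tour trees~\cite{HK99} and top trees~\cite{AHLT05}, with the sketches of one family attached to the nodes. In time $\tilde O(1)$ these structures can link and cut, change a sketch, identify the tree of a node, and sum the sketches over a tree. In the same time they can compare nodes in Euler tour order, compute distances and lowest common ancestors, and find the edge at a given distance along a path.

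\subsection{Repairing a Forest}

Let $T$ be a spanning forest of $G$, and let $G'$ arise from $G$ by $x\ge1$ updates. Suppose that $T$ is stored with a sketch family of $G'$ whose randomness is independent of $T$, $G$, and $G'$. The procedure $\Repair$ computes a forest $T'$ of $G'$ as follows.

\begin{enumerate}
\item Mark the endpoints of all updated edges. Take the minimal subforest of $T$ that connects all marked nodes lying in a common tree, and also mark its nodes of degree at least $3$. This gives at most $4x$ marked nodes. They divide the subforest into fewer than $4x$ paths, which we call \emph{segments}.
\item From every segment $P$ remove one edge $f_P$, chosen with probability proportional to its weight. Let $F$ be the remaining forest. Each tree of $F$ has at most one marked node. If it has one, we call the tree a \emph{piece} and the marked node its \emph{root}. Let $\dep(v)$ be the distance in $F$ from $v$ to its root.
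\item The \emph{core} $C$ is the multigraph whose nodes are the pieces and whose edges are the edges of $G'$ between different pieces. An edge $e=(u,v)$ of $C$ has capacity $c(e)$ and length $\lambda(e)=w(e)+\dep(u)+\dep(v)$. We do not construct $C$. Instead, for each $r$, we use the sketches to compute a $K$-certificate of $G^{(r)}$ with the pieces contracted. Let
\[
\tilde c(e)=\sum_r2^r\cdot(\text{number of units of $e$ in the $r$-th certificate}),
\]
and let $\tilde C$ consist of the edges with $\tilde c(e)>0$.
\item Apply Theorem~\ref{thm:static} to $\tilde C$ with lengths $\lambda$ and capacities $\tilde c$. This gives a forest $\hat T$. Return $T'=F\cup\hat T$.
\end{enumerate}

An updated edge of $T$ has two marked endpoints, so it is a segment by itself and is removed in Step~2. Thus $F$ is a forest in $G'$. A tree of $F$ without a marked node spans a component of $G$ that no update has touched, so no edge of $G'$ leaves the union of the pieces. In Step~3 we discard any reported edge that is not an edge of $G'$ between two different pieces. So even if the sketches fail, or if $T$ is not spanning, $T'$ is a forest in $G'$ that differs from $T$ in $O(x)$ edges.

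The procedure takes time $\tilde O(x)$. To find the segments, root each relevant tree at a marked node, sort its marked nodes in Euler tour order, and take the lowest common ancestors of consecutive ones. The remaining steps use $\tilde O(x)$ operations on the stored forest and one static computation on $\tilde O(x)$ edges. Afterwards we link the edges $f_P$ again, which restores $T$.

\begin{lemma}\label{lem:core}
$\E\bigl[\sum_{e\in E(C)}c(e)\lambda(e)\bigr]\le\vol(G')+3\cost_G(T)$.
\end{lemma}

\begin{proof}
The terms $c(e)w(e)$ sum to at most $\vol(G')$. The endpoints of an updated edge are roots and have depth $0$. Let $e=(u,v)$ be any other edge of $G'$. It is also an edge of $G$, and we let $Q$ be the path from $u$ to $v$ in $T$.

If $e$ belongs to $C$, then $Q$ contains a removed edge. Let $f_P$ be the first one. From $u$ we can reach its root in $F$ by following $Q$ up to $f_P$ and then following a part of $P$. The same holds for $v$ and the last removed edge on $Q$. Therefore
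\[
\dep(u)+\dep(v)\ \le\ w(Q)+2\sum_{P:\,f_P\in Q}w(P).
\]
The edge $f_P$ lies on $Q$ with probability $w(P\cap Q)/w(P)$, and the segments are edge-disjoint. So the right-hand side has expectation at most $3w(Q)=3\dist_T(e)$.
\end{proof}

We say that $\Repair$ \emph{succeeds} if all certificates are correct and every cut has at least a quarter as much capacity in $\tilde C$ as in $C$. Let $\mathbf 1_s$ be the indicator of this event.

\begin{lemma}\label{lem:sparsifier}
Conditioned on any outcome of Step~2, $\Repair$ succeeds with high probability, and $\E[\mathbf 1_s\,\tilde c(e)]\le(r_{\max}+1)\,c(e)$ for every edge $e$ of $C$.
\end{lemma}

\begin{proof}
The pieces are independent of the sketch family, so the certificates are correct with high probability. A correct certificate contains only sampled units, and $G^{(r)}$ contains at most $2^{-r}c(e)$ units of $e$ in expectation. This proves the second claim.

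For the first claim, apply Theorem~\ref{thm:sampling} to the multigraph of the units of $C$. For each edge $e$, let $r(e)\le r_{\max}$ be the integer with $p_e\le2^{-r(e)}<2p_e$. We can generate the sample of that theorem by taking the units of $e$ that were sampled for $G^{(r(e))}$ and keeping each with probability $p_e2^{r(e)}$.

A minimum cut of $C$ between the endpoints of $e$ has in expectation $\gamma_e2^{-r(e)}<2\rho$ units in $G^{(r(e))}$. By the Chernoff bound, it has at most $K$ units with probability at least $1-2^{-12\rho}$. In that case all sampled units of $e$ belong to the certificate for $r(e)$. Each of them adds $2^{r(e)}\ge1/(2p_e)$ to $\tilde c(e)$. So, with high probability, $\tilde c$ is on every edge at least half of the capacity assigned by Theorem~\ref{thm:sampling}, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:repair}
If $\Repair$ succeeds, then $T'$ is a spanning forest of $G'$. Moreover,
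\[
\E[\mathbf 1_s\cost_{G'}(T')]\ \le\ O(\log^3n)\cdot\bigl(\cost_G(T)+\vol(G')\bigr).
\]
\end{lemma}

\begin{proof}
On success, $\tilde C$ and $C$ have the same connected components, so $T'$ is spanning. An edge of $G'$ with both endpoints in one tree of $F$ was not updated and keeps its tree path. These edges contribute at most $\cost_G(T)$.

Every edge $f$ of $\hat T$ yields a path of length $\lambda(f)$ in $T'$ between the roots of its two pieces. So an edge $e=(u,v)$ of $C$ satisfies
\[
\dist_{T'}(e)\le\dep(u)+\dep(v)+\dist_{\hat T}(e)\le\lambda(e)+\dist_{\hat T}(e),
\]
where distances in $\hat T$ are taken with respect to $\lambda$. For $f\in\hat T$, let $U_f$ be one of the two sets of pieces into which the removal of $f$ divides its tree. The path of $e$ in $\hat T$ uses $f$ exactly when $e$ leaves $U_f$. Writing $\capa$ for the capacity of a cut, we get
\[
\sum_{e\in E(C)}c(e)\dist_{\hat T}(e)=\sum_{f\in\hat T}\lambda(f)\capa_C(U_f)\le4\sum_{f\in\hat T}\lambda(f)\capa_{\tilde C}(U_f)=4\sum_{e\in E(\tilde C)}\tilde c(e)\dist_{\hat T}(e).
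\]
By Theorem~\ref{thm:static}, the last expression is at most $4\alpha\sum_e\tilde c(e)\lambda(e)$. The lengths $\lambda$ are fixed after Step~2. So by Lemma~\ref{lem:sparsifier}, the edges of $C$ contribute in expectation at most $1+4\alpha(r_{\max}+1)=O(\log^3n)$ times $\E[\sum_ec(e)\lambda(e)]$. Lemma~\ref{lem:core} completes the proof.
\end{proof}

\subsection{Fully Dynamic Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We keep forests $T_0,\dots,T_k$ and output $T_k$. We also keep $k$ independent sketch families of the \emph{current} graph. For $1\le i\le k$, the $i$-th family is stored with $T_{i-1}$. An update changes these families in time $\tilde O(k)$.

The algorithm works in phases. If a phase starts with $m_0$ edges, it lasts for $q=\max\{1,\lfloor m_0/2\rfloor\}$ updates, and we set $b=\max\{2,\lceil q^{1/k}\rceil\}$. At the start of the phase we compute $T_0$ by Theorem~\ref{thm:static}, with lengths $w$ and capacities $c$, and we set all other forests equal to $T_0$. After the $t$-th update of the phase, for $1\le t<q$, we do the following.
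\begin{enumerate}
\item Let $i\ge1$ be the smallest index such that $b^{k-i}$ divides $t$.
\item Apply $\Repair$ to $T_{i-1}$ and the updates made since $T_{i-1}$ was last set, using the $i$-th sketch family.
\item Set $T_i,\dots,T_k$ to the result.
\end{enumerate}
The forest $T_{i-1}$ was last set at the most recent multiple of $b^{k-i+1}$; for $i=1$ this is the start of the phase, since $t<b^k$. So $\Repair$ receives fewer than $b^{k-i+1}$ updates. The forest $T_{i-1}$ does not depend on the sketch families with index $i$ or higher. As the adversary is oblivious, the independence assumption of $\Repair$ is satisfied.

We first bound the update time. A repair at index $i$ takes time $\tilde O(b^{k-i+1})$. Each of the old forests $T_i,\dots,T_k$ was obtained from the current $T_{i-1}$ by repairs at distinct indices $j\ge i$. So it differs from $T_{i-1}$, and hence from the new forest, in $\sum_{j\ge i}O(b^{k-j+1})=O(b^{k-i+1})$ edges. We record the changes made by each repair, so we can bring all stored forests up to date in time $\tilde O(kb^{k-i+1})$. Index $i$ is used at most once in $b^{k-i}$ updates. Summing over $i$ gives amortized time $\tilde O(k^2b)=\tilde O(m^{1/k})$. Starting a phase takes time $\tilde O(k(m_0+1))$, which we charge to the updates of the previous phase.

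We now bound the stretch. At the start of a phase, $\cost(T_0)\le2\alpha Wm_0$. During the phase the graph has between $m_0/2$ and $3m_0/2$ edges, so its volume is at most $3Wm_0$. At any fixed time, $T_k$ is derived from $T_0$ by a chain of at most $k$ repairs. With high probability all of them succeed, and then $T_k$ is a spanning forest of the current graph. Applying Lemma~\ref{lem:repair} along the chain shows that this event contributes at most $O(\log^3n)^{k+1}\cdot Wm_0$ to the expected cost. It thus contributes at most $(\log n)^{O(k)}$ to the expected average stretch. Finally, every spanning forest has average stretch at most $nW$. So outcomes in which a repair fails but $T_k$ is nevertheless spanning add a negligible amount, provided the constant $a$ is large enough.
\end{proof}

\end{document}
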